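\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:algo}}
\newtheorem*{thmB}{Theorem \ref{thm:filling}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}

\title{Computing skein modules with $q$-holonomic sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
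\maketitle

\begin{abstract}
We give an algorithm that computes the Kauffman bracket skein module over $\Q(A)$ of any closed oriented $3$-manifold: it finds a basis and writes any link in that basis. For manifolds bounded by tori, it finds a finite presentation over the quantum torus. As an application, we prove a surgery formula for every $3$-manifold bounded by one torus. With finitely many exceptions, the dimension of the skein module of a Dehn filling is a seminorm of the slope plus a term that depends only on the slope modulo $2$. The seminorm, the correction term and the exceptional values are all computable.
\end{abstract}

\section{Introduction}

The Kauffman bracket skein module $Sk(X)$ of an oriented $3$-manifold $X$ is the $\Q(A)$-vector space spanned by isotopy classes of framed links in $X$, modulo the Kauffman relations. It has infinitely many generators and relations, but it is finite dimensional when $X$ is closed. This was conjectured by Witten and proved in \cite{GJS23}; a constructive proof was given in \cite{BD25}.

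Finding the dimension is a different problem. Upper bounds come from explicit spanning sets \cite{BD25,Bel26}, and lower bounds come from quantum invariants \cite{GM19} or from $SL_2(\C)$-characters \cite{DKS25}. Exact values are known for special families, such as lens spaces \cite{HP93}, products of a surface and a circle \cite{DW21}, and certain surgeries on torus knots and two-bridge knots \cite{DKS25,Kal26}. In general one can use a Heegaard splitting to write down larger and larger finite portions of a presentation, as in \cite{GJS23}. However, a relation among short links might only follow from relations among very long ones. To our knowledge, no general criterion was available for deciding when to stop.

We obtain such a criterion from $q$-holonomic sequences. Belletti \cite{Bel25} proved that a sequence in $r$ variables is $q$-holonomic as soon as it satisfies one recurrence for each choice of $r+1$ of the $2r$ basic operators. Using \cite{BD25}, he deduced that the colorings of a link in a closed manifold form a $q$-holonomic sequence of skeins. The hypothesis of his theorem is a finite list of identities, so a machine can verify it. We show that one $q$-holonomic sequence contains a spanning set of $Sk(X)$, that finitely many more contain all the relations, and that only a computable finite part of each sequence matters.

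If $\partial X$ consists of $s$ tori, its skein algebra embeds in the quantum Weyl algebra $\W_s$, and we set $\V(X)=\W_s\otimes_{Sk(\partial X)}Sk(X)$. This module contains $Sk(X)$, and equals it when $X$ is closed. Our main result is the following.

\begin{thmA}
There is an algorithm which, given a compact oriented $3$-manifold $X$ bounded by $s\geq0$ tori, computes a finite presentation of the $\W_s$-module $\V(X)$ and the class in it of any framed link. In particular, equality in $Sk(X)$ is decidable, and for closed $X$ the dimension and a basis of $Sk(X)$ are computable.
\end{thmA}

When $s=1$, the module $\V(X)$ determines the skein modules of all the Dehn fillings $X(a)$ at once.

\begin{thmB}
Let $X$ be a compact oriented $3$-manifold bounded by a torus. There are a seminorm $\|\cdot\|$ on $H_1(\partial X;\R)$, which is a maximum of finitely many integral linear forms, and a function $\tau:H_1(\partial X;\Z/2)\setminus\{0\}\to\frac12\Z$, such that
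$$\dim Sk(X(a))=\tfrac12\|a\|+\tau(a\bmod 2)$$
for all but finitely many primitive classes $a$. The seminorm, the function $\tau$, the exceptional classes and the dimensions of the exceptional fillings are computable.
\end{thmB}

The formulas of \cite{DKS25} for surgeries on the figure-eight knot and on $(2,2n+1)$-torus knots have this shape. They are obtained by counting characters, which requires finite generation over $\Z[A^{\pm1}]$ and a reduced character scheme. Theorem \ref{thm:filling} needs no such hypotheses. Its seminorm is an analog of the Culler-Shalen seminorm \cite{CGLS87}, with $\V(X)$ in place of the character variety.

Our main algebraic tool, Theorem \ref{thm:restriction}, is a $q$-analog of the restriction algorithm for $D$-modules of Oaku and Takayama \cite{OT01}. It relies on $b$-functions, which in the $q$-setting go back to \cite{Sab93}. Holonomicity of skein modules of manifolds with boundary was established, by other methods and without an algorithm, in \cite{JR25}.

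We prove no bound on the running time, and we do not treat boundary of higher genus. We also say nothing about coefficients in $\Z[A^{\pm1}]$; in particular, we do not settle the finite generation conjecture of \cite{DKS25}.

In Section \ref{sec:eff} we show how to compute with $q$-holonomic sequences in several variables. Section \ref{sec:appl} contains the applications. In Subsection \ref{ssec:spin} we find recurrences for spin networks, in Subsection \ref{ssec:algo} we prove Theorem \ref{thm:algo}, and in Subsection \ref{ssec:filling} we prove Theorem \ref{thm:filling}.

\section{Effective $q$-holonomic sequences}\label{sec:eff}

\textbf{Notation:} We put $\K=\Q(A)$ and $q=A^2$, and write tuples in boldface. The algebra $\W_r$ is generated over $\K$ by $L_1^{\pm1},M_1^{\pm1},\dots,L_r^{\pm1},M_r^{\pm1}$. The generators commute, except that $L_iM_i=qM_iL_i$. The span of the monomials of length at most $t$ is $\F_t\W_r$. A module with a finite generating set $J$ is \emph{$q$-holonomic} if $\dim(\F_t\W_r\cdot J)=O(t^r)$.

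We use the following facts from \cite{Sab93}; see also \cite{GL16}. The algebra $\W_r$ is Noetherian. The $q$-holonomic modules are closed under submodules, quotients and extensions. A non-zero finitely generated module satisfies \emph{Bernstein's inequality}: $\dim(\F_t\W_r\cdot J)\geq ct^r$ for some $c>0$.

These facts are stated over $\C(q)$. Growth rates are unchanged by extension of scalars and by finite restriction of scalars, so they also hold over any subfield of $\C(A)$ containing $q$. This includes $\K$, and also $\K(z)$, which we embed by sending $z$ to a transcendental number. The same remark applies to the next theorem.

\begin{thm}[{\cite[Theorem 2.7]{Bel25}}]\label{thm:elim}
Let $x$ be an element of a $\W_r$-module. Suppose that for every choice of $r+1$ of the variables $L_1,\dots,L_r,M_1,\dots,M_r$, some non-zero operator in those variables annihilates $x$. Then $\W_rx$ is $q$-holonomic.
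\end{thm}

To \emph{give} or \emph{compute} a module means to give or compute a finite presentation. The algebra $\W_r$ is the quotient of a ring of $4r$ skew-commuting variables by $2r$ central elements, so Gr\"obner bases are available \cite{KW90,BGV03}. They decide equality in a given module. They also compute the relations among finitely many of its elements, with coefficients in $\W_r$ or, by elimination, in the subalgebra generated by some of the variables and their inverses.

\subsection{Reduction to finitely many values}

Let $r\geq1$ and let $N$ be a $q$-holonomic $\W_r$-module generated by $x_1,\dots,x_m$. Write $L=L_r$, $M=M_r$ and $B=\W_{r-1}[M^{\pm1}]$; notice that $M$ is central in $B$. For $I\subseteq\Z$, let $N_I$ be the $B$-submodule generated by the $L^kx_i$ with $k\in I$.

\begin{lem}\label{lem:b}
There are a non-zero polynomial $\beta\in\K[M]$ and an integer $\ell\geq1$ such that $\beta(M)x_i\in N_{[-\ell,-1]}\cap N_{[1,\ell]}$ for all $i$.
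\end{lem}

\begin{proof}
The $B$-module $Q=N_{\leq0}/N_{\leq-1}$ is generated by the images of the $x_i$. Suppose that $\K(M)\otimes_{\K[M]}Q\neq0$. Bernstein's inequality for $\W_{r-1}$ over the field $\K(M)$ gives at least $ct^{r-1}$ elements $y\in\sum_i\F_t\W_{r-1}x_i$ whose images in $Q$ are independent over $\K[M]$.

The elements $L^kM^jy$ with $0\leq j,k\leq t$ are then independent over $\K$. Indeed, given a relation, take the largest $k$ that occurs, multiply by $L^{-k}$ and reduce modulo $N_{\leq-1}$. This gives $ct^{r+1}$ independent elements in $\sum_i\F_{3t}\W_rx_i$, which is impossible for large $t$.

Hence a non-zero polynomial in $M$ sends every $x_i$ into $N_{\leq-1}$. In the same way, another one sends every $x_i$ into $N_{\geq1}$. Let $\beta$ be their product.
\end{proof}

\begin{thm}\label{thm:restriction}
Given a $q$-holonomic $\W_r$-module $N$, one can compute the $\W_{r-1}$-module $N/(M_r-1)N$ and the class in it of any element of $N$. This module is $q$-holonomic. The same holds for $N/(L_r-1)N$.
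\end{thm}

\begin{proof}
By listing the identities that hold in $N$, we find $\beta$ and $\ell$ as in Lemma \ref{lem:b}. Multiplying by $L^k$ gives
\begin{equation}\label{eq:shift}
\beta(q^kM)L^kx_i\in N_{[k-\ell,k-1]}\cap N_{[k+1,k+\ell]}.
\end{equation}
By comparing degrees in $A$, we find $w\geq\ell$ such that $\beta(q^k)\neq0$ for $|k|>w$. Put $Y=N_{[-w,w]}$ and consider the exhaustive filtration
$$Y\subseteq N_{[-w,w+1]}\subseteq N_{[-w-1,w+1]}\subseteq N_{[-w-1,w+2]}\subseteq\cdots$$
Each successive quotient is generated over $B$ by the $L^kx_i$ for a single $k$ with $|k|>w$. By \eqref{eq:shift} it is killed by $\beta(q^kM)$, which is coprime to $M-1$. So $M-1$ acts bijectively on each successive quotient, and therefore on $N/Y$. The snake lemma gives
$$N/(M-1)N\cong Y/(M-1)Y.$$
We compute the $B$-module $Y$ by elimination and then set $M=1$. The class of any element is found by using \eqref{eq:shift} to move it into $Y$ modulo $(M-1)N$.

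It remains to bound the growth. Let $Y'\subseteq Y$ consist of the elements killed by a power of $M-1$. Since $B$ is Noetherian, $Y'$ is generated over $\W_{r-1}$ by a finite set $J'$. The spaces $L^k\F_t\W_{r-1}J'$ with $0\leq k\leq t$ lie in distinct generalized eigenspaces of $M$. Their sum is therefore direct, and it has dimension $O(t^r)$. So $Y'$ is $q$-holonomic over $\W_{r-1}$.

Next, suppose that $y_1,\dots,y_p\in\sum_{i,|k|\leq w}\F_t\W_{r-1}L^kx_i$ have independent images in $Y/(Y'+(M-1)Y)$. As $M-1$ is injective on $Y/Y'$, the elements $(M-1)^jy_h$ with $0\leq j\leq t$ are independent. Hence $p=O(t^{r-1})$. Thus $Y/(M-1)Y$ is an extension of two $q$-holonomic modules.

The last statement follows by applying the automorphism $L\mapsto M^{-1}$, $M\mapsto L$.
\end{proof}

If $V$ is a $\W_s$-module, the space $S_r(V)$ of sequences $\Z^r\to V$ is a module over $\W_{r+s}=\W_r\otimes\W_s$. For $i\leq r$, the operator $L_i$ replaces $n_i$ by $n_i+1$, and $M_i$ multiplies by $q^{n_i}$.

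\begin{dfn}
A \emph{certificate} for $f\in S_r(V)$ is a finite list of operators in $\W_{r+s}$ that annihilate $f$ and generate a left ideal $\mathfrak a$ such that $\W_{r+s}/\mathfrak a$ is $q$-holonomic.
\end{dfn}

\begin{cor}\label{cor:universal}
Given a left ideal $\mathfrak a$ such that $\W_{r+s}/\mathfrak a$ is $q$-holonomic, one can compute a $q$-holonomic $\W_s$-module $U$, a finite set $\Sigma\subseteq\Z^r$, and any value of a sequence $u\in S_r(U)$, with the following properties:
\begin{enumerate}
\item $\mathfrak a$ annihilates $u$, and $u(\Sigma)$ generates $U$;
\item every $f\in S_r(V)$ annihilated by $\mathfrak a$ equals $\varphi\circ u$ for some $\W_s$-linear map $\varphi:U\to V$.
\end{enumerate}
In particular, $f(\Sigma)$ generates the same $\W_s$-submodule of $V$ as all the values of $f$.
\end{cor}

\begin{proof}
Let $N=\W_{r+s}/\mathfrak a$, with generator $x$, and let $U=N/\sum_{i\leq r}(M_i-1)N$. We compute $U$ by applying Theorem \ref{thm:restriction} $r$ times. The generators obtained are the classes $u(\bn)=[L^{\bn}x]$ for $\bn$ in an explicit box $\Sigma$.

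The map $N\to S_r(U)$ sending $y$ to the sequence $\bn\mapsto[L^{\bn}y]$ is $\W_{r+s}$-linear, because $[L^{\bn}M_iy]=q^{n_i}[L^{\bn}y]$. So $\mathfrak a$ annihilates $u$. Finally, if $\mathfrak a$ annihilates $f$, the map $Px\mapsto(Pf)(\mathbf 0)$ kills every $(M_i-1)N$ with $i\leq r$, and it induces $\varphi$.
\end{proof}

\subsection{Effective closure properties}

The following operations are known to preserve $q$-holonomicity \cite{GL16}. We need to carry certificates through them.

\begin{prop}\label{prop:closure}
From certificates for $f,g\in S_r(V)$ and $h\in S_r(\K)$, one can compute certificates for:
\begin{enumerate}
\item $Pf+P'g$, for any $P,P'\in\W_{r+s}$;
\item $f\circ\alpha$, for any affine map $\alpha:\Z^{r'}\to\Z^r$;
\item the product $hf$;
\item $\sum_{n_r\in\Z}f(\bn)$, provided the sum is finite for all $n_1,\dots,n_{r-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that a given $q$-holonomic module maps linearly to a space of sequences. Then generators for the annihilator of one of its elements form a certificate for the image of that element. Let $N_f$ be the cyclic module defined by the certificate of $f$.

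For (1), use $N_f\oplus N_g$. For (4), every sequence in the image of $N_f$ has finite support in $n_r$, and summation factors through $N_f/(L_r-1)N_f$. Theorem \ref{thm:restriction} computes this module. Likewise, restriction to $n_r=0$ factors through $N_f/(M_r-1)N_f$.

The external product $h(\mathbf m)f(\bn)$ has the union of the two certificates as a certificate. An invertible affine change of variables acts on certificates by an automorphism of $\W_r$, which distorts the filtration by at most a constant factor.

For (2), take the external product of $1$ and $f$, change variables to get $(\mathbf m,\bn)\mapsto f(\bn+\alpha(\mathbf m))$, and restrict to $\bn=\mathbf 0$. For (3), apply (2) to the external product of $h$ and $f$.
\end{proof}

\begin{dfn}\label{dfn:elementary}
A $\K$-valued sequence is \emph{elementary} if it is built, by a known finite sequence of the operations above, from sequences of the following two kinds:
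\begin{enumerate}
\item sequences in one variable that vanish for $n<0$ and satisfy a known first order recurrence, with coefficients in $\K[q^{\pm n}]$, for $n\geq0$;
\item $(-1)^{l(\bn)}A^{Q(\bn)}$, where $l$ and $Q$ are polynomials with integer coefficients, of degrees at most $1$ and $2$.
\end{enumerate}
\end{dfn}

The first kind includes the delta function $\delta$, the indicator function of $\N$, and the quantum factorials $(q;q)_n$ and $[n]!$ with their inverses, all extended by zero. A certificate is obtained by multiplying the recurrence by $1-q^{n+1}$. A sequence of the second kind has a certificate consisting of $r$ operators $L_i^2-\kappa_iM^{\boldsymbol\beta_i}$ with $\kappa_i\in\K^\times$. Hence we can compute a certificate for any elementary sequence.

\section{Applications}\label{sec:appl}

Throughout this section, $X$ is a compact connected oriented $3$-manifold bounded by $s\geq0$ tori. It is given by a triangulation, with a meridian and a longitude on each torus.

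Let $\T$ be the algebra with basis $e_u$, $u\in H_1(T^2;\Z)$, and product $e_ue_v=A^{\det(u,v)}e_{u+v}$. Let $\sigma$ be the involution $e_u\mapsto e_{-u}$. By \cite{FG00}, $Sk(T^2\times I)$ is isomorphic to the invariant subalgebra $\T^\sigma$, and a simple closed curve of class $a$ corresponds to $e_a+e_{-a}$.

If $\det(b,a)=1$, then $L=e_b$ and $M=-e_a$ identify $\T$ with $\W_1$. The curves $b$ and $a$ become $L+L^{-1}$ and $-M-M^{-1}$. Over $\K$ these two curves generate $\T^\sigma$, since the two resolutions of their crossing are linear combinations of their two products, and this can be iterated.

In this way $Sk(\partial X)$ is the algebra of invariants of $(\Z/2)^s$ acting on $\W_s$, and we define
$$\V(X)=\W_s\otimes_{Sk(\partial X)}Sk(X).$$
Averaging shows that $Sk(\partial X)$ is a direct summand of $\W_s$ as a bimodule. Therefore $Sk(X)\to\V(X)$ is injective.

We use the standard description of handle attachments \cite{HP93,Prz99}. Attaching a $3$-handle does not change the skein module. Suppose $2$-handles are attached to $Y$ along curves $\gamma_j$, and cut each $\gamma_j$ at two fixed points into arcs $\alpha_j,\alpha_j'$. The new skein module is the quotient of $Sk(Y)$ by the \emph{slides}
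\begin{equation}\label{eq:slide}
(x\cup\alpha_j)-(x\cup\alpha_j'),
\end{equation}
where $x$ ranges over the framed tangles in $Y$ ending at the two points of $\gamma_j$. Indeed, a generic isotopy crosses the cocores one strand at a time.

\subsection{Recurrences for spin networks}\label{ssec:spin}

Define the Chebyshev polynomials for all $n\in\Z$ by $S_{-1}=0$, $S_0=1$ and $S_{n+1}+S_{n-1}=xS_n$. For a framed link $K\subseteq X$ with $k$ components, let $J^K(\bn)\in\V(X)$ be the skein obtained by cabling the $i$-th component with $S_{n_i-1}$. The next lemma is an effective form of \cite[Theorem 3.8]{Bel25}, and its proof follows the one given there.

\begin{lem}\label{lem:link}
One can compute a certificate for $J^K$.
\end{lem}

\begin{proof}
The exterior $X_K$ is the exterior of a link with $k+s$ components in a closed manifold. Choose any $k+s+1$ of its meridians and longitudes. By \cite[Corollary 1.7]{BD25}, some non-zero ordered polynomial in these curves annihilates the empty link in $Sk(X_K)$. We can find such a polynomial by search, since a skein vanishes exactly when this is witnessed by finitely many skein relations and piecewise linear isotopies.

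For $y\in Sk(X_K)$, consider the sequence obtained by filling in the components of $K$ with the cables $S_{n_i-1}$. Multiplying $y$ by the $i$-th longitude or meridian applies $L_i+L_i^{-1}$ or $-M_i-M_i^{-1}$ to this sequence. This holds both for the tori around $K$ and for the tori of $\partial X$.

So each polynomial gives an operator that annihilates $J^K$ and involves only the chosen $k+s+1$ variables. The operator is non-zero, because distinct ordered monomials have distinct leading terms. By Theorem \ref{thm:elim}, these operators form a certificate.
\end{proof}

From the triangulation, write $X$ as a handlebody $H$ of genus at least $2$ with $2$- and $3$-handles attached. Write $H=P\times I$, where the surface $P$ is a ribbon neighborhood of a trivalent graph $\Gamma$ with $d$ edges. The discs $D_\epsilon$ dual to the edges $\epsilon$ cut $H$ into balls, one for each vertex.

A coloring $\bc\in\Z^d$ is \emph{admissible} if, at each vertex, the three colors have even sum and satisfy the triangle inequalities. Admissible colorings correspond to multicurves in $P$, by placing $c_\epsilon$ parallel strands along $\epsilon$. Inserting a Jones-Wenzl projector on each edge gives the spin network $\Gamma(\bc)$. The multicurves form a basis of $Sk(H)$ \cite{Prz99}, and by triangularity so do the $\Gamma(\bc)$. We set $\Gamma(\bc)=0$ for inadmissible $\bc$.

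\begin{lem}\label{lem:recoupling}
Let $G\subseteq H$ be a trivalent ribbon graph, possibly with circle components. For a coloring $\bb$ of $G$, write
$$G(\bb)=\sum_{\bc}R_G(\bb,\bc)\,\Gamma(\bc)\quad\text{in }Sk(H),$$
with $R_G(\bb,\bc)=0$ unless both colorings are admissible. Then $R_G$ is elementary.
\end{lem}

\begin{proof}
Recoupling theory \cite{KL94,MV94} uses the loop and theta values, their inverses, the tetrahedron value and the twist coefficients. Each is a product, or a finite sum of products, of signs, powers of $A$ with quadratic exponent, and quantum factorials and their inverses. The arguments are colors and half-sums of colors. A half-sum can be turned into a summation variable by inserting a delta function. So these functions, extended by zero to inadmissible colors, are elementary.

Fuse the strands of $G$ that cross each $D_\epsilon$ into a single edge, of color $c_\epsilon$. Each ball now contains a colored graph with three legs. This is a multiple of the standard vertex, and the multiple is the value of its closure in $S^3$ divided by a theta value.

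The value in $S^3$ is found by removing the crossings with fusion and twist moves, and then reducing the planar graph with recoupling moves. The sequence of moves depends only on $G$. Every sum that occurs is finite, because the triangle inequalities bound each new color in terms of the old ones.
\end{proof}

\begin{prop}\label{prop:spin}
Let $E(\bc)$ be the image of $\Gamma(\bc)$ in $\V(X)$. One can compute a certificate for $E\in S_d(\V(X))$.
\end{prop}

\begin{proof}
We express $E$ through colored links, in three steps.

\emph{Projectors.} A meridian around an edge of color $j$ multiplies it by $\omega_j=-q^{j+1}-q^{-j-1}$. Let
$$p_m(x)=\prod_{j=0}^{m-1}\frac{x-\omega_j}{\omega_m-\omega_j}=\sum_{k\geq0}\pi(m,k)S_k(x).$$
A meridian cabled with $p_m$ acts as the Jones-Wenzl projector on $m$ parallel strands, and as zero on fewer strands. If $x=-z-z^{-1}$, then $(z-z^{-1})S_k(x)=(-1)^k(z^{k+1}-z^{-k-1})$ and
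$$(z-z^{-1})\,p_m(x)=\frac{q^{m(m+1)}(1-q^{m+1})}{(q;q)_{2m+1}}\;z^{-m-1}(z+1)\prod_{j=-m}^m(z-q^j).$$
By the $q$-binomial theorem, $\pi$ (extended by zero) is elementary.

\emph{Linear families of colorings.} Fix admissible colorings $\bc_0,\dots,\bc_l$ with $\bc_1,\dots,\bc_l$ linearly independent. For $\bn\in\N^l$ put $\bc(\bn)=\bc_0+\sum_in_i\bc_i$. Let $C_0,\dots,C_l$ be the multicurves of $\bc_0,\dots,\bc_l$, placed at distinct heights in $P\times I$. Let $K$ be their union with the meridians $\mu_\epsilon=\partial D_\epsilon$.

Cable $C_0$ with $S_1$, each component of $C_i$ with $S_{n_i}$, and $\mu_\epsilon$ with $p_{c_\epsilon(\bn)}$. We claim that the result is
\begin{equation}\label{eq:cable}
A^{Q(\bn)}\,\Gamma(\bc(\bn)),
\end{equation}
where $Q$ is an explicit quadratic polynomial with integer coefficients.

The non-leading terms of $S_{n_i}$ have too few strands along some edge, so the meridians kill them. The leading term consists of parallel copies of the $C_i$, with a projector on each edge.

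Since the $C_i$ lie at distinct heights, we may isotope them independently in $P$. Draw all their arcs disjointly near the vertices. Along each edge, join the ends belonging to each $C_i$ in an order-preserving way. All crossings then lie in braids along the edges, and a projector absorbs each crossing at the cost of a factor $A^{\pm1}$. A crossing between $C_i$ and $C_j$ becomes $n_in_j$ crossings of the same sign, where $n_0=1$. This proves \eqref{eq:cable}.

Expanding each $p_m$, we see that $E(\bc(\bn))$ is a finite sum of values of $J^K$, at arguments that are affine in $\bn$ and in the summation variables, with elementary coefficients. Let $g(\bn)$ equal $E(\bc(\bn))$ on $\N^l$ and $0$ elsewhere. Lemma \ref{lem:link} and Proposition \ref{prop:closure} give a certificate for $g$. They then give one for
$$\bc\mapsto\sum_{\bn}\delta(\bc-\bc(\bn))\,g(\bn),$$
which is $E$ multiplied by the indicator function of $\bc(\N^l)$.

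\emph{All colorings.} The admissible colorings are the points of a lattice that lie in a pointed rational cone. Decomposing the cone into half-open simplicial cones writes them, effectively, as a finite disjoint union of sets of the form $\bc(\N^l)$. Now add up the corresponding sequences.
\end{proof}

\subsection{Computing the skein module}\label{ssec:algo}

\begin{thm}\label{thm:algo}
There is an algorithm which, given a compact oriented $3$-manifold $X$ bounded by $s\geq0$ tori, computes a finite presentation of the $\W_s$-module $\V(X)$ and the class in it of any framed link. The module $\V(X)$ is $q$-holonomic. In particular, equality in $Sk(X)$ is decidable, and for closed $X$ the dimension and a basis of $Sk(X)$ are computable.
\end{thm}

\begin{proof}
Apply Corollary \ref{cor:universal} to the certificate of Proposition \ref{prop:spin}. We get a $q$-holonomic $\W_s$-module $U$, a sequence $u\in S_d(U)$ whose values generate $U$, and a linear map $\varphi:U\to\V(X)$ with $\varphi\circ u=E$. We will compute the kernel of $\varphi$.

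We first arrange the slides \eqref{eq:slide} into finitely many sequences. Put the two marked points of the attaching curve $\gamma_j$ on the boundary of one of the balls of $H$. By fusion along the discs $D_\epsilon$, every tangle ending at these points is a linear combination of colorings of one fixed graph. This graph is $\Gamma$ with one vertex replaced by a trivalent tree with five leaves; two of the leaves end at the marked points and have color $1$.

Closing this graph with $\alpha_j$ or $\alpha_j'$ gives two ribbon graphs $G_j,G_j'$ with the same set of edges. The slides are spanned by the differences $G_j(\bb)-G_j'(\bb)$, where the closing edge has color $1$.

Next, let $t$ be one of the $2s$ meridians and longitudes of $\partial X$. Isotope it onto $\partial H$, away from the attaching regions. Then $t\cdot\Gamma(\bb)=\sum_{\bc}R_t(\bb,\bc)\Gamma(\bc)$ in $Sk(H)$, where $R_t$ comes from the graph $\Gamma\cup t$ with $t$ colored $1$.

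Let $\chi$ be the indicator function of the admissible colorings, which is elementary. Consider the following finitely many $U$-valued sequences:
\begin{align}
\bc&\mapsto(1-\chi(\bc))\,u(\bc),\label{eq:r0}\\
\bb&\mapsto\sum_{\bc}\big(R_{G_j}(\bb,\bc)-R_{G_j'}(\bb,\bc)\big)u(\bc),\label{eq:r1}\\
\bb&\mapsto\chi(\bb)\,t\cdot u(\bb)-\sum_{\bc}R_t(\bb,\bc)\,u(\bc).\label{eq:r2}
\end{align}
Let $U_0\subseteq U$ be the submodule generated by all their values.

The sequence $u$ has a certificate. By Lemma \ref{lem:recoupling} and Proposition \ref{prop:closure}, we can compute a certificate for each of \eqref{eq:r0}--\eqref{eq:r2}. Corollary \ref{cor:universal} then gives a finite set of their values that generates $U_0$, and each of these values is computable. So we can compute $U/U_0$.

Clearly $\varphi$ kills $U_0$. Conversely, since the admissible $\Gamma(\bc)$ form a basis, the rule $\Gamma(\bc)\mapsto u(\bc)$ defines a linear map $Sk(H)\to U/U_0$. By \eqref{eq:r1} it descends to $Sk(X)$. By \eqref{eq:r2} it is $Sk(\partial X)$-linear. So it extends to a $\W_s$-linear map $\psi:\V(X)\to U/U_0$.

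Using \eqref{eq:r0} for inadmissible colorings, we have $\psi(E(\bc))=u(\bc)$ for every $\bc$. The $E(\bc)$ generate $\V(X)$ and the $u(\bc)$ generate $U$. Hence $\varphi$ and $\psi$ are mutually inverse, and $\V(X)\cong U/U_0$.

To find the class of a link, isotope it into $H$, expand it in the basis $\Gamma(\bc)$, and evaluate $u$. Equality in $U/U_0$ is decidable, and $Sk(X)$ injects into $\V(X)$. If $s=0$, the presentation is a finite matrix over $\K$.
\end{proof}

\begin{obs}
For a link exterior, Theorem \ref{thm:algo} decides membership in the peripheral ideal, that is, the annihilator of the empty link in $Sk(\partial X)$. It also computes generators for the annihilator of the empty link in $\W_s$.
\end{obs}

\subsection{Dehn fillings}\label{ssec:filling}

From now on $s=1$ and $V=\V(X)$. This is a $q$-holonomic $\T$-module, with an involution $\sigma(w\otimes x)=\sigma(w)\otimes x$. It is therefore a module over $R=\T\rtimes\langle\sigma\rangle$.

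The first step is a gluing formula. It is related to the description of the skein category of the torus in \cite{GJV24}; we give a direct proof.

\begin{lem}\label{lem:gluing}
For every primitive class $a$, the space $Sk(X(a))$ is isomorphic to the $(-1)$-eigenspace of $\sigma$ on $V/(e_a+1)V$.
\end{lem}

\begin{proof}
Consider the skein algebra of tangles in $T^2\times I$ with two endpoints at each end. Let $\mathcal Q$ be its quotient by the ideal spanned by the tangles that miss the middle torus. We first show that $\mathcal Q=0$.

Braids on two strands in the torus, framed by a constant vector field, give units of $\mathcal Q$. The half twist $h$ equals $A^{\pm1}$ in $\mathcal Q$, by the skein relation. Let $x_i$ and $y_i$ be the braids in which the $i$-th point goes once around the torus horizontally and vertically. In the braid group:
\begin{itemize}
\item $x_2=h^{\pm1}x_1h^{\pm1}$;
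\item $x_1x_2$ is central, because it is a loop of translations of the torus;
\item $x_1y_1x_1^{-1}y_1^{-1}=h^{\pm2}$, because this loop encircles the second point.
\end{itemize}
In $\mathcal Q$, the first two facts show that $x_1^2$ commutes with $y_1$. The third gives $x_1^2y_1=A^{\pm4}y_1x_1^2$. Since $A^4\neq1$, we get $\mathcal Q=0$.

It follows that every tangle $x$ in $X$ with two endpoints is a linear combination of unions $y\cup x'$. Here $y$ is a tangle in a collar of $\partial X$, and $x'$ is a link outside the collar.

Let $Z$ be the skein module of the filling solid torus, and let $\mathcal I$ be the kernel of the surjection $\T^\sigma\to Z$. The slide \eqref{eq:slide} of $y\cup x'$ is the product of the slide of $y$, which lies in $\mathcal I$, with $x'$. So the slides lie in $\mathcal I\cdot Sk(X)$. Conversely, $\mathcal I\cdot Sk(X)$ vanishes in $Sk(X(a))$. Therefore
$$Sk(X(a))\cong Z\otimes_{\T^\sigma}Sk(X).$$

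Choose $b$ with $\det(b,a)=1$, and put $L=e_b$, $M=-e_a$. The right module $\T/(M-1)\T$ has basis $z_k=[L^k]$, with $z_kM=q^kz_k$ and $\sigma z_k=z_{-k}$. Send $z_k-z_{-k}$ to the core of the solid torus cabled with $S_{k-1}$. This map intertwines the actions of the curves $a$ and $b$, so it identifies the $(-1)$-eigenspace of $\T/(M-1)\T$ with $Z$ as a right $\T^\sigma$-module. Tensoring with $Sk(X)$ proves the lemma.
\end{proof}

Choose generators of $V$, and for each of them a non-zero operator that annihilates it. We call a primitive class $a$ \emph{regular} if it is not parallel to a side of the Newton polygon of any of these operators. All but finitely many primitive classes are regular.

Let $a$ be regular and put $D_a=\K[e_a^{\pm1}]$. Written as Laurent polynomials in $e_b$ over $D_a$, the chosen operators have invertible top and bottom coefficients. So $V$ is finitely generated over $D_a$. Its $D_a$-torsion is a finite dimensional $\T$-submodule, which is zero by Bernstein's inequality. Thus $V$ is free over $D_a$, of some finite rank $\rho_a$.

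\begin{lem}\label{lem:norm}
There is a seminorm $\|\cdot\|$, which is a maximum of finitely many integral linear forms, such that $\rho_a=\|a\|$ for every regular $a$. It can be computed from a presentation of $V$.
\end{lem}

\begin{proof}
If $Y\cap Y'$ has finite codimension in two subspaces $Y,Y'$ of $V$, put
$$[Y:Y']=\dim\frac{Y}{Y\cap Y'}-\dim\frac{Y'}{Y\cap Y'}.$$
This relative index is additive, and it is invariant under linear automorphisms of $V$.

For regular $a$, let $Y_a$ be the $\K[e_a]$-span of a $D_a$-basis of $V$. Since $e_v$ normalizes $D_a$ and $\K[e_a]$, the space $e_vY_a$ is the $\K[e_a]$-span of another basis. Hence $l_a(v)=[Y_a:e_vY_a]$ is defined for all $v\in H_1(\partial X;\Z)$. It is an integral linear form in $v$, and $l_a(a)=\rho_a$.

We claim that $l_a(v)\leq\rho_v$ for every regular $v$. Choose a finite dimensional space $F$ with $e_{-v}Y_a\subseteq Y_a+F$. By induction,
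$$e_{-nv}Y_a\subseteq Y_a+\sum_{j=0}^{n-1}e_{-jv}F.$$
As $V$ is free of rank $\rho_v$ over $D_v$, the last sum has dimension at most $n\rho_v+O(1)$. Thus $n\,l_a(v)=[e_{-nv}Y_a:Y_a]\leq n\rho_v+O(1)$, which proves the claim.

Apply the claim to $\pm v_1,\pm v_2$, for two independent regular classes $v_1,v_2$. It shows that all the $l_a$ belong to an explicit finite set $\Lambda$ of integral forms. Define $\|v\|=\max_al_a(v)$. This function is convex and positively homogeneous, and it equals $\rho_v$ on regular classes. It is even, because $\rho_{-v}=\rho_v$ and regular directions are dense. So it is a seminorm.

For regular $v$, the number $\rho_v=\dim V/(e_v+1)V$ is computable by Theorem \ref{thm:restriction}. The seminorm is linear on each of the finitely many sectors cut out by the differences of elements of $\Lambda$. It is therefore determined by its values at two independent regular classes in each sector.
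\end{proof}

\begin{thm}\label{thm:filling}
Let $X$ be a compact oriented $3$-manifold bounded by a torus, and let $\|\cdot\|$ be the seminorm of Lemma \ref{lem:norm}. There is a function $\tau:H_1(\partial X;\Z/2)\setminus\{0\}\to\frac12\Z$ such that
$$\dim Sk(X(a))=\tfrac12\|a\|+\tau(a\bmod2)$$
for every regular $a$, and hence for all but finitely many primitive classes. The seminorm, the function $\tau$, the exceptional classes and the dimensions of the exceptional fillings are computable.
\end{thm}

\begin{proof}
For $\eta\in H_1(\partial X;\Z/2)$, define a linear form $t_\eta$ on $R$ by
$$t_\eta(e_v)=0,\qquad t_\eta(e_v\sigma)=\begin{cases}1&\text{if }v\equiv\eta\pmod2,\\0&\text{otherwise.}\end{cases}$$
This is a trace. Indeed, $e_u\cdot e_v\sigma=A^{\det(u,v)}e_{u+v}\sigma$ and $e_v\sigma\cdot e_u=A^{\det(u,v)}e_{v-u}\sigma$ have the same image, and $t_\eta$ vanishes on the other products of basis elements.

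For a finitely generated projective $R$-module, defined by an idempotent matrix, apply $t_\eta$ to the sum of the diagonal entries. For a module with a finite resolution by such projectives, take the alternating sum. The result does not depend on the resolution; this is the Hattori-Stallings trace \cite{Bas76}.

Fix a regular $a$, choose $b$ with $\det(b,a)=1$, and write $D=D_a$ and $M=-e_a$. The involutions $\sigma_0=\sigma$ and $\sigma_1=e_b\sigma$ normalize $D$. They generate an infinite dihedral group $\Delta$, and $R=\bigoplus_{g\in\Delta}Dg$. Put $R_i=D\oplus D\sigma_i$.

The action of $\Delta$ on the real line gives the exact sequence
$$0\to\Z[\Delta]\to\Z[\Delta/\langle\sigma_0\rangle]\oplus\Z[\Delta/\langle\sigma_1\rangle]\to\Z\to0.$$
Tensoring it with $V$ gives an exact sequence of $R$-modules
$$0\to R\otimes_DV\to(R\otimes_{R_0}V)\oplus(R\otimes_{R_1}V)\to V\to0.$$
Since $V$ is free of finite rank over $D$ and $2$ is invertible, $V$ is finitely generated and projective over $R_0$ and over $R_1$. So this sequence is a finite projective resolution. The four numbers $t_\eta(V)$ are therefore defined, and they do not depend on $a$.

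Let $\bar a$ be the class of $a$ modulo $2$. The forms $t_0$ and $t_{\bar a}$ vanish on $D$ and on $R_1$. Hence $t_0(V)$ and $t_{\bar a}(V)$ can be computed from an idempotent matrix $p$ over $R_0$ that defines the $R_0$-module $V$.

Now apply the homomorphism $R_0\to\K[\sigma]$ given by $M\mapsto1$. It sends $p$ to an idempotent matrix that defines $V/(M-1)V$. Let $n_+$ and $n_-$ be the dimensions of the two eigenspaces of $\sigma$ on this space. The sum of the diagonal entries of the new matrix is
$$n_+\frac{1+\sigma}2+n_-\frac{1-\sigma}2.$$
Since $M^j\sigma=(-1)^je_{ja}\sigma$, the coefficient of $\sigma$ in the image of any element of $R_0$ is given by $t_0-t_{\bar a}$. We obtain
$$n_+-n_-=2\big(t_0(V)-t_{\bar a}(V)\big),\qquad n_++n_-=\rho_a=\|a\|.$$
By Lemma \ref{lem:gluing},
$$\dim Sk(X(a))=n_-=\tfrac12\|a\|+t_{\bar a}(V)-t_0(V).$$
So we set $\tau(\bar a)=t_{\bar a}(V)-t_0(V)$. It lies in $\frac12\Z$ because $n_-$ and $\|a\|$ are integers.

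Finally, Theorem \ref{thm:algo} computes $V$. From it we compute the finitely many classes that are not regular, and the seminorm. Applying Theorem \ref{thm:algo} to one regular filling in each class modulo $2$ gives $\tau$. Applying it to the fillings that are not regular gives the remaining dimensions.
\end{proof}

\begin{obs}
If $X$ is a solid torus and $X(a)$ is a lens space of order $p$, then $\|a\|=p$, and $\tau$ equals $1$ for even $p$ and $\frac12$ for odd $p$. This agrees with the dimension $\lfloor p/2\rfloor+1$ found in \cite{HP93}.
\end{obs}

\end{document}
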